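\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{agreement}[theorem]{Agreement}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\Dini}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
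\DeclareMathOperator{\diam}{diam}

\title[The Kato Problem for Quasilinear Systems]{The Kato Square Root Problem for Monotone Quasilinear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On an open set $\Omega\subseteq\R^d$ we study systems $-\Div a(x,\nabla u)$ with mixed boundary conditions. The field $a$ is measurable in $x$ and strongly monotone and Lipschitz in the gradient. It need be neither linear nor the derivative of an energy. We prove that the domain of the square root of the associated maximal monotone operator is the energy space, provided that the modulus of smoothness of $a(x,\cdot)$ satisfies a Dini condition. Consequently, the parabolic system has a square integrable time derivative exactly for initial values of finite energy. A counterexample shows that the Dini condition is sharp.
\end{abstract}
\maketitle

\section{Introduction}

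\noindent Let
\begin{align*}
 \A u=-\Div a(x,\nabla u)
\end{align*}
be a system of $m$ equations on an open set $\Omega\subseteq\R^d$, where $a(x,\xi)$ is measurable in $x$ and strongly monotone and Lipschitz in $\xi$. Boundary conditions are encoded in a closed space $\V$ between $H^1_0(\Omega)$ and $H^1(\Omega)$. Then $\B=1+\A$ is maximal monotone in $L^2(\Omega)$. By work of Barbu \cite{Barbu} and Brezis \cite{Brezis72} it has a \emph{square root}, which sends $f$ to $-U'(0)$, where $U$ is the bounded solution of $U''=\B U$ on $(0,\infty)$ with $U(0)=f$. For linear $a$ this is the usual maximal accretive square root. Kato's question \cite{Kato} whether
\begin{align*}
 \dom(\sqrt{1+\A})=\V
\end{align*}
therefore makes sense for all these systems. It also has a concrete meaning: it asks whether the solution of $\partial_tu=\Div a(x,\nabla u)$ has $\partial_tu\in L^2$ precisely when $u(0)\in\V$.

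Two cases are understood. The first is the \emph{variational} case $\B=\partial\Phi$, which corresponds to self-adjoint operators. Here $\frac12\|U'\|^2-\Phi(U)$ is conserved, and this gives the square root property \cite{Brezis72}, \cite[Ch.~V]{BarbuBook}. The parabolic statement follows on testing the equation with $\partial_tu$, see \cite[Thm.~3.6]{BrezisBook}.

The second is the \emph{linear} case. On $\R^d$ it is the theorem of Auscher, Hofmann, Lacey, McIntosh, and Tchamitchian \cite{AHLMT,AHMT}. Lipschitz domains were treated in \cite{AT} and mixed boundary conditions in \cite{AKM}. Egert, Haller-Dintelmann, and Tolksdorf \cite{EHT,EHT2} reached non-smooth geometries by reducing the problem to a property of the Laplacian, and this led to the theorem of Bechtel, Egert, and Haller-Dintelmann on locally uniform domains \cite{BEH}. Recent work concerns Robin conditions \cite{BR}, fractional operators \cite{Haardt}, and kinetic operators \cite{Nystrom}. Quasilinear parabolic equations are among the motivations for this theory \cite{HR}, but the theorems themselves are linear. Their proofs add up test functions, and they obtain one of the two inequalities from the other by duality. We are not aware of a square root theorem for rough systems that are neither linear nor variational.

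Our main result is such a theorem. Its only additional hypothesis on $a$ is a Dini condition on the second differences of $\xi\mapsto a(x,\xi)$. No smallness of the nonlinearity and no regularity in $x$ are required, and mixed boundary conditions on non-smooth sets are allowed. We also show that, among regular moduli, the Dini condition is necessary. In particular, the square root property fails for some strongly monotone Lipschitz systems, although it holds for all linear and all variational ones. Our condition says that $a(x,\cdot)$ lies, uniformly, in the Besov class $\dot B^1_{\infty,1}$, which is familiar from Peller's criterion for operator Lipschitz functions \cite{Peller}.

The heart of the matter is a local theorem, which describes $H^1$ by the distances of a function to solutions of $\A v=0$ on all cubes. For the proof we mollify $a$ in the variable $\xi$ at scale $r$ and let $r$ run from $\infty$, where the field is linear, to $0$. We show that halving $r$ changes the relevant square function by a factor whose logarithm is controlled by an average of the modulus of smoothness. This yields both inequalities at once. The linear theorem on $\R^d$ enters as a known result.

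Several tools are borrowed. The local theorem is modelled on Dorronsoro's theorem on affine approximation \cite{Dorronsoro}. Trees of cubes and their distance functions come from David and Semmes \cite{DS}, and the idea of reaching large coefficients in small steps goes back to David's work on the Cauchy integral \cite{David}. Proposition~\ref{P:linpert} uses the $T(b)$ argument of \cite{AHLMT} in the dyadic form of \cite{AKMq,EHT}. Section~\ref{S:abstract} is nonlinear interpolation in the manner of Tartar \cite{Tartar} and D.~Br\'ezis \cite{DBrezis}, together with Kaplan's use of the Hilbert transform \cite{Kaplan}. The counterexample exploits Whitney's observation that a function can vary along a curve of critical points \cite{Whitney}.

Section~\ref{S:notation} fixes the setting and Section~\ref{S:main} contains the statements. In Section~\ref{S:abstract} we express the square root through resolvents, and in Section~\ref{S:deduction} we derive the main result from the local theorem. The latter is proved in Sections~\ref{S:prelim}--\ref{S:nonlinear}. The counterexample is constructed in Section~\ref{S:counter}.

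\section{Notation and General Assumptions}\label{S:notation}

\noindent Fix $d,m\geq1$ and put $\M:=\R^{m\times d}$. All spaces are real; complex systems are included by separating real and imaginary parts. Unknown functions take values in $\R^m$. We write $\|f\|_E$ for the norm of $L^2(E)$, omitting $E$ if it is the whole underlying set, and $f_E:=\fint_Ef$. The letter $\mathcal M$ denotes the uncentered maximal operator over cubes. The symbols $\lesssim$ and $\simeq$ have their usual meaning.

A cube $Q$ has sidelength $\ell(Q)$, and $cQ$ is its open concentric dilate. The parent of a dyadic cube $Q$ is $\widehat Q$. Sums over cubes always run over dyadic cubes.

\subsection{Fields}

Fix $0<\lambda\leq\Lambda$. A \emph{field} is a map $a:\R^d\times\M\to\M$, measurable in $x$, such that $a(x,0)=0$ and
\begin{align*}
 (a(x,\xi)-a(x,\eta))\cdot(\xi-\eta)\geq\lambda|\xi-\eta|^2,\qquad |a(x,\xi)-a(x,\eta)|\leq\Lambda|\xi-\eta|
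\end{align*}
for all $x,\xi,\eta$. A field given for $x$ in a subset is extended by $\lambda\xi$. We mostly suppress $x$, and $D$ denotes the derivative in $\xi$. An \emph{$a$-solution} in an open set $B$ is a function $v\in H^1(B)$ with $\Div a(\nabla v)=0$. For any Sobolev function $v$,
\begin{align*}
 a_v(x,\xi):=a(x,\nabla v(x)+\xi)-a(x,\nabla v(x))
\end{align*}
is again a field. The \emph{modulus of smoothness} of $a$ and its Dini integral are
\begin{align*}
 \omega_a(r):=\sup_{x,\,\xi,\,|h|\leq r}\frac{|a(x,\xi+h)-2a(x,\xi)+a(x,\xi-h)|}{r},\qquad \Dini(a):=\int_0^\infty\omega_a(r)\,\frac{\mathrm dr}{r}.
\end{align*}
Always $\omega_a\leq2\Lambda$, and $\omega_a=0$ for linear fields.

\subsection{Geometric setup}

\begin{assumption}\label{A:geo}
The set $\Omega\subseteq\R^d$ is open and the following hold.
\begin{itemize}
\item[$(\V)$] The space $\V$ is closed in $H^1(\Omega)$, contains $H^1_0(\Omega)$, and satisfies $\varphi\V\subseteq\V$ for all scalar $\varphi\in C_c^\infty(\R^d)$.
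\item[$(\partial\Omega)$] There is $\sigma>0$ such that for all balls $B$ of radius $r\leq1$ and all $s>0$,
\begin{align*}
 |\{x\in B:\dist(x,\partial\Omega)<sr\}|\lesssim s^\sigma r^d .
\end{align*}
\item[(P)] There are $q\in(1,2)$, $c\geq1$, and $r_0>0$ with the following property. For $u\in\V$ and a ball $B$ of radius $r\leq r_0$ centered in $\partial\Omega$ there is $u^B\in\R^m$ such that $\varphi u^B\in\V$ for all scalar $\varphi\in C_c^\infty(B)$ and, with $q'=q/(q-1)$,
\begin{align*}
 \Big(r^{-d}\int_{B\cap\Omega}|u-u^B|^{q'}\Big)^{1/q'}\lesssim r\Big(r^{-d}\int_{cB\cap\Omega}|\nabla u|^q\Big)^{1/q}.
\end{align*}
\end{itemize}
\end{assumption}

Increasing $q$ weakens (P), so we assume $q\geq\frac{2d}{d+1}$. Then the same inequality holds on balls inside $\Omega$, with $u^B=u_B$.

\begin{remark}
For $\Omega=\R^d$ the last two conditions are void. They also hold in the standard setting for mixed boundary conditions \cite{EHT2}: $\Omega$ is bounded, $\Gamma\subseteq\partial\Omega$ is a closed $(d-1)$-set or empty, there are bi-Lipschitz charts around $\overline{\partial\Omega\setminus\Gamma}$, and $\V$ is the closure of the smooth functions vanishing near $\Gamma$. Indeed, $\partial\Omega$ is then a $(d-1)$-set, and $(\partial\Omega)$ follows by the covering argument of \cite[Lem.~7.6]{EHT}. For (P), extend $u$ to $2B$ by zero or by reflection in a chart. If $B\cap\Gamma=\emptyset$, let $u^B$ be the mean of the extension. Otherwise let $u^B=0$ and use the capacitary Sobolev--Poincar\'e inequality \cite[Sec.~14.1]{Mazya}.
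\end{remark}

\subsection{The operator and its square root}

Put $\HH:=L^2(\Omega)$ and define $\A,\B:\V\to\V^*$ by
\begin{align*}
 \langle\A u,v\rangle:=\int_\Omega a(\nabla u)\cdot\nabla v,\qquad \B:=1+\A .
\end{align*}
Let $\dom(\A):=\{u\in\V:\A u\in\HH\}$. We constantly use that a strongly monotone Lipschitz map from a Hilbert space to its dual is a bi-Lipschitz bijection.

Let $\Delta_\V$ be the Laplacian with form domain $\V$. For $|s|\leq1$ let $\V_s$ be the Hilbert space with norm $\|f\|_{(s)}:=\|(1-\Delta_\V)^{s/2}f\|$, so that $\V_1=\V$ and $\V_{-1}=\V^*$. The trace space of $\mathcal E:=H^1(0,\infty;\HH)\cap L^2(0,\infty;\V)$ is $\V_{1/2}$. For $f\in\V_{1/2}$ there is a unique $U\in\mathcal E$ with $U''=\B U$ and $U(0)=f$. Define $\N f=-U'(0)\in\V_{-1/2}$ by
\begin{align}\label{E:DtN}
 \langle\N f,\Psi(0)\rangle=\int_0^\infty\langle U',\Psi'\rangle+\langle\B U,\Psi\rangle\dd t\qquad(\Psi\in\mathcal E).
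\end{align}
The map $\N:\V_{1/2}\to\V_{-1/2}$ inherits strong monotonicity and Lipschitz continuity from $\B$. The \emph{square root} $\sqrt{1+\A}$ is the restriction of $\N$ to $\{f\in\V_{1/2}:\N f\in\HH\}$. It is maximal monotone and generates the semigroup $f\mapsto U(t)$, as in \cite{Barbu,Brezis72}.

\section{Main Results}\label{S:main}

\begin{theorem}\label{T:main}
Suppose that Assumption~\ref{A:geo} holds and let $a$ be a field with $\Dini(a)<\infty$. Then
\begin{align*}
 \dom(\sqrt{1+\A})=\V\quad\text{with}\quad\|\sqrt{1+\A}\,f\|_{L^2(\Omega)}\simeq\|f\|_{H^1(\Omega)}\qquad(f\in\V),
\end{align*}
and $\sqrt{1+\A}:\V\to L^2(\Omega)$ is bijective. The constants have the form $Ce^{C\Dini(a)}$, where $C$ depends only on $d$, $m$, $\lambda$, $\Lambda$, and the geometry.
\end{theorem}

\begin{corollary}\label{C:parabolic}
In the same setting let $0<t_1<\infty$, $F\in L^2((0,t_1)\times\Omega)$, and $f\in L^2(\Omega)$. The weak solution $u\in L^2(0,t_1;\V)\cap H^1(0,t_1;\V^*)$ of
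\begin{align}\label{E:parabolic}
 \partial_tu+\A u=F,\qquad u(0)=f,
\end{align}
satisfies $\partial_tu\in L^2((0,t_1)\times\Omega)$ if and only if $f\in\V$. In this case, with a constant depending also on $t_1$,
\begin{align*}
 \sup_{0\leq t\leq t_1}\|u(t)\|_\V^2+\int_0^{t_1}\|\partial_tu\|^2+\|\A u\|^2\dd t\lesssim\|f\|_\V^2+\int_0^{t_1}\|F\|^2\dd t .
\end{align*}
\end{corollary}

In words:

\medskip
\begin{center}
\begin{minipage}{0.86\textwidth}
\textit{The estimate that gradient flows owe to their energy remains true for monotone systems that have no energy, as long as the nonlinearity is Dini smooth.}
\end{minipage}
\end{center}
\medskip

The Dini condition cannot be relaxed, neither at $0$ nor at $\infty$.

\begin{theorem}\label{T:sharp}
Let $\omega:(0,\infty)\to(0,1]$ satisfy $\omega(r)\leq\max\{r/s,s/r\}^{1/4}\,\omega(s)$ for all $r,s>0$, and suppose $\int_0^\infty\omega(r)\,\frac{\mathrm dr}{r}=\infty$. Let $\Omega=(0,1)^d$, $m=26$, and $\V=H^1(\Omega)$. There is a field $a$ with $\lambda=\frac12$, $\Lambda=2$, and $\omega_a\leq\omega$, and there is $f\in\V$, such that $f\notin\dom(\sqrt{1+\A})$. Moreover, the solution of \eqref{E:parabolic} with this $f$ and $F=0$ has $\partial_tu\notin L^2$.
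\end{theorem}

\begin{remark}
\begin{enumerate}
\item We have $\Dini(a)<\infty$ if $a(x,\xi)=A_0(x)\xi+n(x,\xi)$, where $n$ and $Dn$ are globally H\"older continuous in $\xi$ with exponents in $(0,1)$, uniformly in $x$. Examples are the saturating laws $A_0(x)\xi+(1+|\xi|^2)^{-s}A_1(x)\xi$ with $s>0$ and bounded, measurable, non-symmetric $A_0$, $A_1$, whenever they are strongly monotone.
\item On $\R^d$ a dilation gives $\|\sqrt{\eps^2+\A}\,f\|\simeq\eps\|f\|+\|\nabla f\|$ uniformly in $\eps>0$.
\item Nonlinear fields that are homogeneous of degree one in $\xi$ have constant $\omega_a$ and are not covered by Theorem~\ref{T:main}. We also do not know whether Theorem~\ref{T:sharp} holds for scalar equations in high dimensions.
\end{enumerate}
\end{remark}

Theorem~\ref{T:main} rests on a local statement in which no boundary appears. For an open ball or cube $B$ put
\begin{align*}
 \beta^a(f,B):=(\diam B)^{-1}\inf\big\{\|f-v\|_B: v\text{ is an $a$-solution in }B\big\}.
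\end{align*}

\begin{theorem}\label{T:local}
Let $a$ be a field with $\Dini(a)<\infty$. For every dyadic cube $Q$ and every $f\in H^1(4Q)$,
\begin{align*}
 \sum_{R\subseteq Q}\beta^a(f,3R)^2&\lesssim\|\nabla f\|_{4Q}^2,\\
 \|\nabla f\|_Q^2&\lesssim\ell(Q)^{-2}\|f-f_{4Q}\|_{4Q}^2+\sum_{R\subseteq Q}\beta^a(f,4R)^2 .
\end{align*}
The constants have the form $Ce^{C\Dini(a)}$ with $C=C(d,m,\lambda,\Lambda)$.
\end{theorem}

\section{Square Roots and Resolvents of Monotone Operators}\label{S:abstract}

\noindent In this section $a$ is an arbitrary field and no geometry is used. The resolvents $J_s:=(1+s\A)^{-1}$ are contractions of $\HH$ fixing $0$. From $u=J_s(u+s\A u)$ we get
\begin{align}\label{E:K}
 \|f-J_sf\|\leq2\|f-u\|+s\|\A u\|\qquad(f\in\HH,\ u\in\dom(\A)).
\end{align}
Given $f\in\HH$, put $u_{-1}:=0$, $e_{-1}:=\|f\|$, and for $k\geq0$
\begin{align*}
 u_k:=J_{4^{-k}}f,\qquad e_k=e_k(f):=2^k\|f-u_k\|=2^{-k}\|\A u_k\| .
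\end{align*}
Let $\Q(f)^2:=\sum_{k\geq-1}e_k^2$. By strong monotonicity, $w_k:=u_{k+1}-u_k$ satisfies
\begin{align}\label{E:wk}
 2^k\|w_k\|+\|w_k\|_\V+2^{-k}\|\A u_{k+1}-\A u_k\|\lesssim\tilde e_k:=e_k+e_{k+1}\qquad(k\geq-1).
\end{align}
We write $\Pi_k$ for the spectral projection of $(1-\Delta_\V)^{1/2}$ onto $[1,2^k)$.

\subsection{The square root}

\begin{lemma}\label{L:half}
Let $f\in\V_{1/2}$. Then $\N f\in\V_{1/2}$ if and only if $f\in\V$ and $\B f\in\V_{-1/2}$. In this case $\|\N f\|_{(1/2)}\simeq\|\B f\|_{(-1/2)}$.
\end{lemma}

\begin{proof}
On $\Pi_n\HH$ consider the Lipschitz map $\B_n:=\Pi_n\B$ and define $\N_n$ from it as in \eqref{E:DtN}. The maps $\N_n$ are bi-Lipschitz from $\|\cdot\|_{(1/2)}$ to $\|\cdot\|_{(-1/2)}$, uniformly in $n$. Solutions $U\in\mathcal E$ of $U''=\B_nU$ are of class $C^2$ and satisfy $U'=-\N_nU$. Hence $\|U'(h)-U'(0)\|_{(-1/2)}\simeq\|U(h)-U(0)\|_{(1/2)}$. Dividing by $h$ and letting $h\to0$ gives
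\begin{align}\label{E:galerkin}
 \|\B_ng\|_{(-1/2)}\simeq\|\N_ng\|_{(1/2)}\qquad(g\in\Pi_n\HH).
\end{align}
By C\'ea's lemma, applied in $\V$ and in $\mathcal E$, we have $\B_n^{-1}\Pi_ng\to\B^{-1}g$ in $\V$ and $\N_n^{-1}\Pi_ng\to\N^{-1}g$ in $\V_{1/2}$ for $g\in\V_{-1/2}$. In particular, $f_n:=\N_n^{-1}\Pi_n\N f\to f$ in $\V_{1/2}$.

Let $f\in\V$ with $\B f\in\V_{-1/2}$. Then $g_n:=\B_n^{-1}\Pi_n\B f\to f$, so $\N_ng_n-\N_nf_n\to0$ and $\N_ng_n\to\N f$ in $\V_{-1/2}$. Now \eqref{E:galerkin} gives $\|\N f\|_{(1/2)}\lesssim\|\B f\|_{(-1/2)}$.

Let $\N f\in\V_{1/2}$. By \eqref{E:galerkin} a subsequence of $\B_nf_n$ converges weakly in $\V_{-1/2}$ to some $h$ with $\|h\|_{(-1/2)}\lesssim\|\N f\|_{(1/2)}$. Put $g_n:=\B_n^{-1}\Pi_nh$. As $f_n-g_n$ converges strongly in $\V_{1/2}$, we obtain $\|f_n-g_n\|_\V^2\lesssim\langle\B_nf_n-\Pi_nh,f_n-g_n\rangle\to0$ along the subsequence. Thus $f=\B^{-1}h$.
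\end{proof}

\begin{proposition}\label{P:sqrt}
A function $f\in\HH$ belongs to $\dom(\sqrt{1+\A})$ if and only if $\Q(f)<\infty$, and then $\|\sqrt{1+\A}\,f\|\simeq\Q(f)$.
\end{proposition}

\begin{proof}
Let $\Q(f)<\infty$. By \eqref{E:wk} and the interpolation inequality,
\begin{align*}
 \|w_j\|_{(1/2)}\lesssim2^{-j/2}\tilde e_j,\qquad\|\B u_{j+1}-\B u_j\|_{(-1/2)}\lesssim2^{j/2}\tilde e_j .
\end{align*}
Sum the first bound over $j\geq k$ and the second over $j<k$. Then $f\in\V_{1/2}$, and Lemma~\ref{L:half} yields
\begin{align*}
 \|(\Pi_{k+1}-\Pi_k)\N f\|&\lesssim2^{k/2}\|\N f-\N u_k\|_{(-1/2)}+2^{-k/2}\|\N u_k\|_{(1/2)}\\
 &\lesssim\sum_j2^{-|j-k|/2}\tilde e_j .
\end{align*}
Hence $\|\N f\|\lesssim\Q(f)$.

Conversely, let $g:=\N f\in\HH$. Then $\|f\|\lesssim\|g\|$, and the numbers
\begin{align*}
 c_k:=2^{k/2}\|g-\Pi_kg\|_{(-1/2)}+2^{-k/2}\|\Pi_kg\|_{(1/2)}\qquad(k\geq0)
\end{align*}
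satisfy $\sum c_k^2\lesssim\|g\|^2$. Put $f_k:=\N^{-1}\Pi_kg$, $y_1:=\Pi_k(f-f_k)$, and $y_0:=f-f_k-y_1$. By Lemma~\ref{L:half} and the Lipschitz continuity of $\N^{-1}$ and $\B^{-1}$,
\begin{align*}
 2^k\|y_0\|+\|y_1\|_\V+2^{-k/2}\|\A f_k\|_{(-1/2)}\lesssim c_k .
\end{align*}
The function $z:=u_k-f_k-y_1\in\V$ solves
\begin{align*}
 4^kz+\A u_k-\A(f_k+y_1)=4^ky_0-\big(\A(f_k+y_1)-\A f_k\big)-\A f_k .
\end{align*}
Test with $z$ and use $\|z\|_{(1/2)}\leq2^{-k/2}(2^k\|z\|+\|z\|_\V)$ to get $2^k\|z\|\lesssim c_k$. Since $f-u_k=y_0-z$, it follows that $e_k\lesssim c_k$.
\end{proof}

\subsection{The parabolic problem}

\begin{proposition}\label{P:parabolic}
The weak solution of \eqref{E:parabolic} has $u'\in L^2(0,t_1;\HH)$ if and only if $\Q(f)<\infty$. Then, with a constant depending on $t_1$,
\begin{align*}
 \sup_t\Q(u(t))+\|u'\|_{L^2(0,t_1;\HH)}\lesssim\Q(f)+\|F\|_{L^2(0,t_1;\HH)} .
\end{align*}
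\end{proposition}

\begin{proof}
Testing with $u$ bounds $\sup_t\|u(t)\|$ by the right-hand side. Suppose $u'\in L^2(0,t_1;\HH)$, so that $\A u$ lies in the same space. For $t\leq t_1/2$ and $4^{-k}\leq t_1/2$, apply \eqref{E:K} to $u(t)$ and $u(t+s)$ and average in $s$:
\begin{align*}
 e_k(u(t))^2\lesssim\int_{4^{-k-1}}^{4^{-k}}\Big(\fint_t^{t+s}\|u'\|\Big)^2+\|\A u(t+s)\|^2\dd s .
\end{align*}
Hardy's inequality gives $\Q(u(t))\lesssim\|u(t)\|+\|u'\|_{L^2(\HH)}+\|\A u\|_{L^2(\HH)}$. For $t>t_1/2$ use $t-s$ instead.

It remains to bound $u'$ when $\Q(f)<\infty$. We extend $u$ to $\R$. For $t>t_1$ let it solve $u'+\B u=0$. Put $u(t):=J_{|t|}f$ for $-1\leq t<0$ and $u(t):=\B^{-1}((2+t)_+f)$ for $t<-1$. The identity $J_sf=J_r(f+(r-s)\A J_sf)$ shows $\|u'\|\leq\|\A u\|$ on $(-1,0)$. Moreover, by \eqref{E:K} with $u=u_k$,
\begin{align*}
 \int_{-1}^0\|\A u\|^2\dd t=\int_0^1\|f-J_sf\|^2\,\frac{\mathrm ds}{s^2}\lesssim\Q(f)^2 .
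\end{align*}
So $u\in L^2(\R;\V)\cap H^1(\R;\V^*)$ solves $u'+\B u=G$ on $\R$, where $\|G\|_{L^2(\HH)}\lesssim\Q(f)+\|F\|_{L^2(\HH)}$.

Let $z:=u(\cdot+h)-u$, and let $\mathbf H$ be the Hilbert transform in time, with the sign for which $\int\langle z',\mathbf Hz\rangle=\||\partial_t|^{1/2}z\|_{L^2(\HH)}^2$. Test the equation for $z$ with $z+\eps\mathbf Hz$. For a small fixed $\eps$ the contribution of $\B$ is non-negative, and $\int\langle z',z\rangle=0$. Therefore
\begin{align*}
 \||\partial_t|^{1/2}z\|_{L^2(\HH)}^2\lesssim\||\partial_t|^{-1/2}(G(\cdot+h)-G)\|_{L^2(\HH)}^2 .
\end{align*}
Integrate against $h^{-2}\dd h$ over $(0,\infty)$. Since $\int_0^\infty|e^{ih\tau}-1|^2h^{-2}\dd h=\pi|\tau|$, Plancherel's theorem gives $\|u'\|_{L^2(\HH)}\lesssim\|G\|_{L^2(\HH)}$.
\end{proof}

\section{The Proof of Theorem~\ref{T:main}}\label{S:deduction}

\noindent Here we take Theorem~\ref{T:local} for granted. In view of Propositions~\ref{P:sqrt} and~\ref{P:parabolic} and the bijectivity of $\N$, both Theorem~\ref{T:main} and Corollary~\ref{C:parabolic} follow once we show
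\begin{align}\label{E:goal}
 \{f\in\HH:\Q(f)<\infty\}=\V\quad\text{with}\quad\Q(f)\simeq\|f\|_\V .
\end{align}

\subsection{Local estimates}

The next two lemmas hold for all fields.

\begin{lemma}\label{L:beta}
Let $B$ be an open ball or cube of diameter $r$, let $f\in L^2(B)$, and let $u\in H^1(B)$ with $\Div a(\nabla u)\in L^2(B)$.
\begin{enumerate}
\item There is an $a$-solution $v$ in $B$ with $\|f-v\|_B\lesssim\|f-u\|_B+r^2\|\Div a(\nabla u)\|_B$.
\item Suppose $u-\tau^2\Div a(\nabla u)=f$, where the function $\tau$ satisfies $\mu r/2\leq\tau\leq2\mu r$ for some $\mu\in(0,1]$. Then, with a constant independent of $\mu$,
\begin{align*}
 r^{-1}\|f-u\|_{\frac12B}\lesssim\beta^a(f,B)+\mu\,r^{-1}\|f-u\|_B .
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) take the $a$-solution $v\in u+H^1_0(B)$, test with $u-v$, and use Poincar\'e's inequality. For (ii) let $v$ be any $a$-solution in $B$ and $w:=u-v$. Then $\tau^{-2}w-\Div a_v(\nabla w)=\tau^{-2}(f-v)$. Test with $\eta^2w$, where $\eta$ is a cut-off between $\frac12B$ and $B$. This gives $\|\eta w/\tau\|\lesssim\|(f-v)/\tau\|_B+r^{-1}\|w\|_B$. Hence $\|\eta w\|\lesssim\|f-v\|_B+\mu\|w\|_B$, and the claim follows.
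\end{proof}

\begin{lemma}[Meyers]\label{L:meyers}
There is $p=p(d,m,\lambda,\Lambda)>2$ with the following properties.
\begin{enumerate}
\item If $B$ is a ball or cube of diameter $r$, $w\in H^1(2B)$, and $-\Div a(\nabla w)=h$, then
\begin{align*}
 \Big(\fint_B|\nabla w|^p\Big)^{1/p}\lesssim\Big(\fint_{2B}|\nabla w|^2+r^2|h|^2\Big)^{1/2}.
\end{align*}
\item If $a$ is linear, the $a$-solution $v$ in a cube $Q$ with boundary values $\xi x$ satisfies $\fint_Q|\nabla v|^p\lesssim|\xi|^p$.
\end{enumerate}
Under Assumption~\ref{A:geo} there are $\tilde p>2$ and $C,r_1>0$ such that the inequality in \emph{(i)}, with $\tilde p$ and $CB$ in place of $p$ and $2B$, holds for $w\in\dom(\A)$, $h=\A w$, and all balls with $r\leq r_1$. Here $\nabla w$ and $h$ are extended by zero.
\end{lemma}

\begin{proof}
Items (i) and (ii) are classical, see \cite{Meyers} and \cite[Ch.~V]{Giaquinta}. For the last statement, a small ball $B$ that meets $\Omega$ lies in $\frac12B'$, where $B'$ has comparable size and is either contained in $\Omega$ or centered in $\partial\Omega$. Testing with $\eta^2(w-w^{B'})\in\V$ and using (P) gives
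\begin{align*}
 \fint_B|\nabla w|^2\lesssim\Big(\fint_{CB}|\nabla w|^q\Big)^{2/q}+r^2\Big(\fint_{CB}|h|^q\Big)^{2/q}.
\end{align*}
Consider these inequalities inside a ball $B_0$, rescaled to unit size, and normalize $\|\nabla w\|_{B_0}+\|h\|_{B_0}=1$. As $d(1-q/2)\leq2$, the last term is at most a multiple of $\fint_{CB}|h|^q$. Since $|h|^q\in L^{2/q}(B_0)$, Gehring's lemma \cite[Prop.~V.1.1]{Giaquinta} applies.
\end{proof}

\subsection{Verification of \eqref{E:goal}}

Consider dyadic cubes $R$ with $\ell(R)\leq1$ that meet $\Omega$. Call $R$ \emph{interior} if $8R\subseteq\Omega$, and a \emph{boundary cube} otherwise. The maximal interior cubes $W$ partition $\Omega$, and the cubes $4W$ have bounded overlap. If $\ell(W)<1$, then $\dist(\cdot,\partial\Omega)\simeq\ell(W)$ on $4W$. By $(\partial\Omega)$ the boundary cubes inside any dyadic cube $Q$ have total measure $\lesssim|Q|$. Let $f\in\V$.

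\emph{Upper bound.} Fix a small sidelength $2^{-j}$ and let $u:=u_{j+i}$. On each interior cube $R$ of this size apply Lemma~\ref{L:beta}(ii) with $B=3R$ and $\mu\simeq2^{-i}$. A boundary cube $R$ lies in $\frac12B$ for a ball $B$ of comparable size centered in $\partial\Omega$. There the proof of Lemma~\ref{L:beta}(ii) works with the constant $v=f^B$, because $\eta^2(u-f^B)\in\V$. By (P),
\begin{align*}
 2^j\|f-f^B\|_{B\cap\Omega}\lesssim G_R|R|^{1/2},\qquad G:=\mathcal M(\mathbf 1_\Omega|\nabla f|^q)^{1/q}.
\end{align*}
Sum the squares and fix $i$ so large that the terms with $\mu$ can be absorbed:
\begin{align*}
 e_{j+i}^2\lesssim\sum_{\substack{R\text{ interior}\\ \ell(R)=2^{-j}}}\beta^a(f,3R)^2+\sum_{\substack{R\text{ boundary}\\ \ell(R)=2^{-j}}}G_R^2|R| .
\end{align*}
Now sum over $j$. Theorem~\ref{T:local} on the cubes $W$ bounds the first sum by $\|\nabla f\|^2$. Carleson's embedding theorem bounds the second by $\|G\|^2\lesssim\|\nabla f\|^2$. The finitely many remaining $k$ satisfy $e_k\leq2^{k+1}\|f\|$. Thus $\Q(f)\lesssim\|f\|_\V$.

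\emph{Lower bound.} By Lemma~\ref{L:beta}(i) with $u=u_k$, the sum of $\beta^a(f,4R)^2$ over the interior cubes of sidelength $2^{-k}$ is $\lesssim e_k^2$. Let $\Sigma_k$ be the union of the $4W$ with $\ell(W)=2^{-k}$. Theorem~\ref{T:local} and Poincar\'e's inequality for $u_k$ give
\begin{align*}
 \|\nabla f\|^2\lesssim\Q(f)^2+\sum_{k\geq0}\|\nabla u_k\|_{\Sigma_k}^2 .
\end{align*}
We have $u_k=\sum_{j=-1}^{k-1}w_j$. Apply the last part of Lemma~\ref{L:meyers} to $w_j$, the field $a_{u_j}$, and $h=\A u_{j+1}-\A u_j$, on a cover of $\R^d$ by balls of size $\simeq2^{-j}$. By $(\partial\Omega)$ the set $\Sigma_k$ fills a fraction $\lesssim2^{-\sigma(k-j)}$ of each ball. So H\"older's inequality and \eqref{E:wk} yield
\begin{align*}
 \|\nabla w_j\|_{\Sigma_k}\lesssim2^{-\sigma(1/2-1/\tilde p)(k-j)}\,\tilde e_j .
\end{align*}
Young's inequality gives $\|f\|_\V\lesssim\Q(f)$.

Finally, let $f\in\HH$ with $\Q(f)<\infty$. For $0\leq k\leq n$ contractivity gives $e_k(u_n)\leq e_k(f)+2^{k-n+1}e_n(f)$, and for $k>n$ we get $e_k(u_n)\leq2^{n-k}e_n(f)$ from \eqref{E:K}. Hence $\|u_n\|_\V\lesssim\Q(u_n)\lesssim\Q(f)$. As $u_n\to f$ in $\HH$, we conclude $f\in\V$. This proves \eqref{E:goal}. \qed

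\section{The Proof of Theorem~\ref{T:local}: Preliminaries}\label{S:prelim}

\begin{agreement}
In Sections~\ref{S:prelim}--\ref{S:nonlinear} all implicit constants depend only on $d$, $m$, $\lambda$, and $\Lambda$. We decrease the exponent $p>2$ of Lemma~\ref{L:meyers} so that $d(\frac12-\frac1p)\leq\frac12$, and we fix $\alpha\in(0,\frac13]$ with $\frac\alpha2+\frac{1+\alpha}{p}\leq\frac12$.
\end{agreement}

The numbers $\beta^a$ are hard to compare for different fields. We replace them by functions built from a resolvent of variable scale.

\begin{lemma}\label{L:resolvent}
Let $c_0:=\sqrt\lambda/(4\Lambda)$, let $\tau\geq0$ be $c_0$-Lipschitz on $\R^d$, and let $O:=\{\tau>0\}$. For every field $a$ and $f\in L^2(O)$ there is a unique $u=J^a_\tau f$ with $u,\tau\nabla u\in L^2(O)$ and $u-\tau^2\Div a(\nabla u)=f$ in $O$. Moreover,
\begin{align}\label{E:lip}
 \|J^a_\tau f-J^a_\tau g\|+\|\tau\nabla(J^a_\tau f-J^a_\tau g)\|\lesssim\|f-g\| .
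\end{align}
If $\tau$ is bounded and $a'$ is another field, then
\begin{align}\label{E:pert}
 \|\tau(J^a_\tau f-J^{a'}_\tau f)\|\lesssim\|\tau^2(a-a')(\nabla J^a_\tau f)\| .
\end{align}
\end{lemma}

\begin{proof}
Let $X$ be the Hilbert space of $u\in H^1_{\mathrm{loc}}(O)$ with $\|u\|^2+\|\tau\nabla u\|^2<\infty$. Cutting off where $\tau$ is small or $|x|$ is large shows that functions with compact support in $O$ are dense in $X$. So the equation means
\begin{align*}
 \int u\cdot\varphi+a(\nabla u)\cdot\nabla(\tau^2\varphi)=\int f\cdot\varphi\qquad(\varphi\in X).
\end{align*}
By the choice of $c_0$, the left-hand side defines a strongly monotone Lipschitz map $X\to X^*$. This gives existence, uniqueness, and \eqref{E:lip}. For \eqref{E:pert} let $w$ be the difference of the two solutions and $G:=(a-a')(\nabla J_\tau^af)$. Taking $\varphi=\tau^2w$ leads to
\begin{align*}
 \|\tau w\|^2+\lambda\|\tau^2\nabla w\|^2\leq\sqrt\lambda\,\|\tau^2\nabla w\|\|\tau w\|+\|\tau^2G\|\big(\|\tau^2\nabla w\|+4c_0\|\tau w\|\big),
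\end{align*}
and the first term on the right can be absorbed.
\end{proof}

For a dyadic cube $R$ let $\tau_R:=c_0\dist(\cdot,\R^d\setminus4R)$. For $f\in L^2(4R)$ define the \emph{defect} and the \emph{slope}
\begin{align*}
 \theta_R^af:=\ell(R)^{-1}\mathbf 1_{3R}\,(f-J^a_{\tau_R}f),\qquad o_R(f):=\ell(R)^{-1}\Big(\fint_{4R}|f-f_{4R}|^2\Big)^{1/2}.
\end{align*}
If $a$ is linear, then so is $\theta_R^a$.

\begin{lemma}\label{L:theta}
Let $a,a'$ be fields and $f\in L^2(4R)$.
\begin{enumerate}
\item If $v$ is an $a$-solution in $4R$, then $\theta^a_Rf=\theta_R^{a_v}(f-v)$. If $h>0$ and $b(\xi):=a(h\xi)/h$, then $\theta_R^af=h\,\theta_R^b(f/h)$.
\item We have $\beta^a(f,3R)\lesssim\|\theta_R^af\|\lesssim\beta^a(f,4R)\lesssim o_R(f)|R|^{1/2}$.
\item If $|a(x,\xi)-a'(x,\xi)|\leq k(x)|\xi|^s$ for $x\in4R$, where $0\leq s\leq1+\alpha$, then
\begin{align*}
 \|\theta_R^af-\theta_R^{a'}f\|\lesssim\Big(\fint_{4R}k^{2/\alpha}\Big)^{\alpha/2}o_R(f)^s\,|R|^{1/2}.
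\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from uniqueness. In (ii), the first inequality is Lemma~\ref{L:beta}(i) for $u:=J^a_{\tau_R}f$. The second follows from (i) and \eqref{E:lip}, and the third holds because constants are solutions.

For (iii) we may assume $\ell(R)=1$; write $\tau=\tau_R$. Comparing $f$ with a constant in \eqref{E:lip} gives $\|u-f\|+\|\tau\nabla u\|\lesssim o_R(f)$. On a Whitney cube $W$ of $4R$, Lemma~\ref{L:meyers}(i) and $d(\frac12-\frac1p)\leq\frac12$ give
\begin{align*}
 \|\tau^{3/2}\nabla u\|_{L^p(W)}\lesssim\|\tau\nabla u\|_{2W}+\|u-f\|_{2W}.
\end{align*}
Hence $\|\tau^{3/2}\nabla u\|_{L^p(4R)}\lesssim o_R(f)$. Since $s\leq\frac43$, we have $\tau^2|\nabla u|^s\lesssim|\tau^{3/2}\nabla u|^s$. Conclude by \eqref{E:pert} and H\"older's inequality.
\end{proof}

A \emph{tree} with \emph{top} $Q$ is a finite family $T$ of dyadic subcubes of $Q$ that contains $Q$ and, with each $R\neq Q$, also $\widehat R$. For a family of functions $(h_R)$ let $\|h\|_{\ell^2(T)}^2:=\sum_{R\in T}\|h_R\|^2$. For $g\in L^2(4Q)$ put
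\begin{align*}
 S_T^a(g)^2&:=o_Q(g)^2|Q|+\|\theta^ag\|_{\ell^2(T)}^2,\\
 [g]_T^2&:=\inf_{u\in H^1(\R^d)}\Big(\|\nabla u\|^2+\sum_{R\in T}o_R(g-u)^2|R|\Big).
\end{align*}
The seminorm $[g]_T$ is the $H^1$ seminorm of $g$ as far as the cubes of $T$ can resolve it. Our goal is $S_T^a(g)\simeq[g]_T$, uniformly in $T$.

\begin{lemma}\label{L:tree}
\begin{enumerate}
\item The sum of $o_R(g)^2|R|$ over the cubes of one generation of $T$ is $\lesssim[g]_T^2$.
\item If $\mathcal P$ is a family of disjoint cubes with $\widehat P\in T$ and $o_P(g)>\eps$ for all $P\in\mathcal P$, then $\sum_{P\in\mathcal P}|P|\lesssim\eps^{-2}[g]_T^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in H^1(\R^d)$. Poincar\'e's inequality gives $o_R(u)^2\lesssim\fint_{4R}|\nabla u|^2$, which proves (i). It also gives $o_P(g)^2\lesssim o_{\widehat P}(g-u)^2+\inf_P\mathcal M(|\nabla u|^2)$. So (ii) follows from the weak type $(1,1)$ of $\mathcal M$.
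\end{proof}

\section{The Proof of Theorem~\ref{T:local}: Linear Fields}\label{S:linear}

\noindent In this section $A$ and $A'$ are linear fields. We use the solution of the linear Kato problem for systems \cite{AHLMT,AHMT,AKMq} in the following form, which combines it with the quadratic estimates for maximal accretive operators \cite[Ch.~7]{Haase}.

\begin{theorem}[Auscher, Hofmann, Lacey, McIntosh, Tchamitchian]
For $L=-\Div A\nabla$ on $\R^d$,
\begin{align*}
 \int_0^\infty\|u-(1+t^2L)^{-1}u\|^2\,\frac{\mathrm dt}{t^3}\simeq\|\sqrt Lu\|^2\simeq\|\nabla u\|^2\qquad(u\in H^1(\R^d)).
\end{align*}
\end{theorem}

Let $\delta$ be a $1$-Lipschitz function on $\R^d$ with positive infimum. Choose balls $B_i=B(x_i,\delta(x_i)/2)$ such that the $\frac1{10}B_i$ form a maximal disjoint family. Then the $\frac12B_i$ cover $\R^d$ and the $B_i$ have bounded overlap. Summing Lemma~\ref{L:beta}(ii) and absorbing, we find a fixed $\mu\leq c_0$ such that
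\begin{align}\label{E:glue}
 \|(g-J^A_{\mu\delta}g)/\delta\|^2\lesssim\sum_i\beta^A(g,B_i)^2\qquad(g\in L^2(\R^d)).
\end{align}
Take $\delta\equiv t/\mu$. Each $B_i$ lies in $2R$ for a dyadic cube with $\ell(R)\simeq t$. Conversely, Lemma~\ref{L:beta}(i) bounds the sum of $\beta^A(g,4R)^2$ over $\ell(R)\simeq t$ by $t^{-2}\|g-(1+t^2L)^{-1}g\|^2$. So the theorem above becomes
\begin{align}\label{E:kato}
 \sum_R\beta^A(u,4R)^2\lesssim\|\nabla u\|^2\lesssim\sum_R\beta^A(u,2R)^2\qquad(u\in H^1(\R^d)).
\end{align}
We first localize this to trees.

\begin{proposition}\label{P:lintree}
For every tree $T$ with top $Q$ and all $g\in L^2(4Q)$ we have $S_T^A(g)\simeq[g]_T$.
\end{proposition}

\begin{proof}
For $u\in H^1(\R^d)$, Lemma~\ref{L:theta}(ii) gives $\|\theta^A_Rg\|\lesssim\beta^A(u,4R)+o_R(g-u)|R|^{1/2}$. Together with \eqref{E:kato} and Lemma~\ref{L:tree}(i) this proves $S:=S_T^A(g)\lesssim[g]_T$.

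For the converse assume $g_{4Q}=0$ and extend $g$ by zero, so that $\|g\|\lesssim\ell(Q)S$. Put
\begin{align*}
 \delta(x):=\min_{R\in T}\big(\ell(R)+\dist(x,R)\big).
\end{align*}
Call a ball or cube $B$ of diameter $r$ \emph{large} if $\delta\leq r$ somewhere in $B$. If $B$ is large and $4r\leq\ell(Q)$, then a cube realizing this value of $\delta$ has an ancestor $R\in T$ with $2r\leq\ell(R)<4r$. Then $B\subseteq3R$, whence $\beta^A(g,B)\lesssim\|\theta_R^Ag\|$. If $4r>\ell(Q)$, we use $\beta^A(g,B)\leq r^{-1}\|g\|_B$. Consequently,
\begin{align}\label{E:large}
 \sum_B\beta^A(g,B)^2\lesssim S^2
\end{align}
for every family of large sets in which those of comparable size have bounded overlap. The balls $B_i$ are large. So by \eqref{E:glue} the functions $u:=J^A_{\mu\delta}g\in H^1(\R^d)$ and $h:=(g-u)/\delta$ satisfy $\|h\|\lesssim S$.

Let $P$ be a dyadic cube and $r:=\diam2P$. If $2P$ is large, then $\delta\leq2r$ on $2P$ and $\beta^A(u,2P)\leq\beta^A(g,2P)+\|\delta h/r\|_{2P}$. If not, then $\delta>r$ on $2P$ and Lemma~\ref{L:beta}(i) gives $\beta^A(u,2P)\lesssim\|rh/\delta\|_{2P}$. Since $\sum_P\mathbf 1_{2P}\min\{\delta/r,r/\delta\}^2\lesssim1$, the estimates \eqref{E:kato} and \eqref{E:large} yield $\|\nabla u\|\lesssim S$. Finally, $\delta\lesssim\ell(R)$ on $4R$ for $R\in T$, and therefore
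\begin{equation*}
 \sum_{R\in T}o_R(g-u)^2|R|\lesssim\sum_{R\in T}\ell(R)^{-2}\|\delta h\|_{4R}^2\lesssim\|h\|^2\lesssim S^2.\qedhere
\end{equation*}
\end{proof}

Linearizations of a field along two nearby solutions are close only in the mean, because gradients of solutions are unbounded. We therefore need the following perturbation estimate.

\begin{proposition}\label{P:linpert}
Let $T$ be a tree such that $(\fint_{4R}|A-A'|^{2/\alpha})^{\alpha/2}\leq\kappa$ for all $R\in T$. Then $\|\theta^Ag-\theta^{A'}g\|_{\ell^2(T)}\lesssim\kappa[g]_T$.
\end{proposition}

\begin{proof}
Put $E_R:=\theta_R^A-\theta_R^{A'}$. Lemma~\ref{L:theta}(iii) gives $\|E_Rg\|\lesssim\kappa\,o_R(g)|R|^{1/2}$. So it suffices to prove $\|Eu\|_{\ell^2(T)}\lesssim\kappa\|\nabla u\|$ for $u\in H^1(\R^d)$.

\emph{Principal part approximation.} If $\ell(R)=2^{-k}$ and $j\geq k-1$, the divergence theorem and the trace inequality give
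\begin{align}\label{E:trace}
 |(\nabla w)_R|^2|R|\lesssim2^{k-j}\big(4^j\|w\|_R^2+\|\nabla w\|_R^2\big)\qquad(w\in H^1(R)).
\end{align}
Let $w$ be the Littlewood--Paley piece of $u$ at frequency $2^j$. The sum of $o_R(w-(\nabla w)_Rx)^2|R|$ over $\ell(R)=2^{-k}$ is $\lesssim2^{-|j-k|}\|\nabla w\|^2$. This follows from \eqref{E:trace} if $j\geq k$ and from Poincar\'e's inequality if $j<k$. Hence $\sum_Ro_R(u-(\nabla u)_Rx)^2|R|\lesssim\|\nabla u\|^2$. Define linear maps $\gamma_R:\M\to L^2$ by $\gamma_R\xi:=E_R(\xi x)$. Then $\|\gamma_R\|^2\lesssim\kappa^2|R|$ and
\begin{align}\label{E:ppa}
 \sum_{R\in T}\|E_Ru-\gamma_R(\nabla u)_R\|^2\lesssim\kappa^2\|\nabla u\|^2 .
\end{align}
By Carleson's embedding theorem it remains to show
\begin{align}\label{E:carleson}
 \sum_{R\in T,\,R\subseteq Q}\|\gamma_R\|^2\lesssim\kappa^2|Q|\qquad(Q\in T).
\end{align}

\emph{Test functions.} Fix $Q\in T$ with center $x_Q$ and a unit vector $\nu\in\M$. Let $v$ and $v'$ be the $A$- and the $A'$-solution in $Q$ with boundary values $\nu(x-x_Q)$. Extend both by the same cut-off of this affine function. Then $(\nabla v)_Q=\nu$ and $\|\nabla v\|^2\leq C_1|Q|$. By Lemma~\ref{L:meyers}(ii),
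\begin{align*}
 \|\nabla(v-v')\|\lesssim\|(A-A')\nabla v\|_Q\lesssim\kappa|Q|^{1/2}.
\end{align*}
If $4R\subseteq Q$, then $E_Rv=\theta_R^{A'}(v'-v)$. So \eqref{E:kato} and \eqref{E:ppa} give
\begin{align}\label{E:Tb}
 \sum_{R\in T,\,4R\subseteq Q}\|\gamma_R(\nabla v)_R\|^2\lesssim\kappa^2|Q| .
\end{align}

\emph{Stopping time.} Let $\mathcal P$ consist of the maximal dyadic $P\subseteq Q$ with $(\nabla v)_P\cdot\nu<\frac12$ or $|(\nabla v)_P|>4C_1$. Let $G$ be the part of $Q$ outside the cubes of the first kind. From $|Q|=\int_Q\nabla v\cdot\nu\leq\frac12|Q|+(C_1|Q||G|)^{1/2}$ we get $|G|\geq|Q|/(4C_1)$. The cubes of the second kind have total measure at most $|Q|/(16C_1)$. Thus $\sum_{P\in\mathcal P}|P|\leq(1-\frac1{8C_1})|Q|$.

Let $\nu_R$ be a unit eigenvector for the largest eigenvalue of $\gamma_R^*\gamma_R$, so that $\|\gamma_R\xi\|\geq\|\gamma_R\|\,|\xi\cdot\nu_R|$. Put
\begin{align*}
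 T_\nu:=\Big\{R\in T:|\nu_R-\nu|\leq\frac1{16C_1}\Big\},\qquad C_\nu:=\max_{Q\in T}\frac1{|Q|}\sum_{R\in T_\nu,\,R\subseteq Q}\|\gamma_R\|^2 .
\end{align*}
If $R\in T_\nu$ lies in $Q$ but in no cube of $\mathcal P$, then $\|\gamma_R\|\leq4\|\gamma_R(\nabla v)_R\|$. The cubes $R\subseteq Q$ with $4R\not\subseteq Q$ have total measure $\lesssim|Q|$. Hence \eqref{E:Tb} implies $C_\nu\leq C\kappa^2+(1-\frac1{8C_1})C_\nu$, that is, $C_\nu\lesssim\kappa^2$. Boundedly many families $T_\nu$ cover $T$, and \eqref{E:carleson} follows.
\end{proof}

\section{The Proof of Theorem~\ref{T:local}: Nonlinear Fields}\label{S:nonlinear}

\noindent Let $\mathcal C(\kappa)$ be the class of fields that are differentiable in $\xi$ with
\begin{align*}
 |Da(x,\xi)-Da(x,\eta)|\leq\kappa|\xi-\eta|^\alpha .
\end{align*}
For $a\in\mathcal C(\kappa)$ the linear field $a^\circ(x,\xi):=Da(x,0)\xi$ satisfies $|a-a^\circ|\leq\kappa|\xi|^{1+\alpha}$. Moreover, $a_v\in\mathcal C(\kappa)$ for every $v$, and $a(h\,\cdot)/h\in\mathcal C(\kappa h^\alpha)$. So a field looks more linear after we subtract a solution and magnify what is left.

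For $n\geq1$ and $\eps>0$ let $K=K(n,\eps)$ be the best constant in
\begin{align}\label{E:H}
 \|\theta^ag-\theta^{a^\circ}g\|_{\ell^2(T)}\leq K\kappa h^\alpha[g]_T .
\end{align}
Here $T$ is any tree with at most $n$ generations, $\kappa,h>0$ satisfy $\kappa h^\alpha\leq\eps^2$, $a\in\mathcal C(\kappa)$, and $o_R(g)\leq h$ for all $R\in T$. By Lemma~\ref{L:theta}(i) the case $h=1$ already determines $K$. By Lemmas~\ref{L:theta}(iii) and~\ref{L:tree}(i) we have $K\lesssim\sqrt n<\infty$.

The next lemma is the main step. We use it first to bound $K$ independently of $n$ and then to compare two nonlinear fields.

\begin{lemma}\label{L:step}
There is $\eps_0=\eps_0(d,m,\lambda,\Lambda)\in(0,1)$ with the following property. Let $0<\eps\leq\eps_0$ and $0<\kappa\leq\eps^2$. Let $T$ be a tree with at most $n$ generations and let $a,a'\in\mathcal C(\kappa)$. Suppose that one of the following holds:
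\begin{itemize}
\item[(I)] $a=(a')^\circ$, and $o_R(f)\leq1$ for all $R\in T$;
\item[(II)] $|a-a'|+|Da-Da'|\leq\kappa$ everywhere, and $K\kappa\leq\eps_0$.
\end{itemize}
Then
\begin{align*}
 \|\theta^af-\theta^{a'}f\|_{\ell^2(T)}\lesssim\kappa\,(\eps^{-1}+K\eps^\alpha)\,S_T^a(f).
\end{align*}
\end{lemma}

\begin{proof}
Let $Q_0$ be the top of $T$ and $S:=S_T^a(f)$.

\emph{Step 1: Reference solutions.} To each $Q\in T$ we attach an $a$-solution $v_Q$ and an $a'$-solution $v_Q'$ in $4Q$. For $Q=Q_0$ both are zero. Otherwise Lemma~\ref{L:beta}(i) provides an $a$-solution $v_Q$ in $3\widehat Q\supseteq5Q$ with
\begin{align*}
 \|f-v_Q\|_{3\widehat Q}\lesssim\ell(Q)\|\theta^a_{\widehat Q}f\|,
\end{align*}
and we let $v_Q'$ be the $a'$-solution in $v_Q+H^1_0(4Q)$. Put $g_Q:=f-v_Q$ and $z_Q:=v_Q-v_Q'$, the latter extended by zero. By construction,
\begin{align}\label{E:tops}
 \sum_{Q\in T}o_Q(g_Q)^2|Q|\lesssim S^2 .
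\end{align}
In case (I), Caccioppoli's inequality and Lemmas~\ref{L:meyers}(i) and~\ref{L:theta}(ii) give
\begin{align}\label{E:vp}
 \Big(\fint_{4Q}|\nabla v_Q|^p\Big)^{1/p}\lesssim o_{\widehat Q}(f)\leq1\qquad(Q\neq Q_0).
\end{align}
Since $2(1+\alpha)\leq p$, we obtain in both cases
\begin{align}\label{E:z}
 \|\nabla z_Q\|\lesssim\|(a-a')(\nabla v_Q)\|_{4Q}\lesssim\kappa|Q|^{1/2}.
\end{align}

\emph{Step 2: Splitting the tree.} We select cubes recursively, beginning with $Q_0$. A selected cube $Q$ is \emph{rough} if $o_Q(g_Q)>\eps$. In that case put $T_Q:=\{Q\}$ and select the children of $Q$ that lie in $T$. Otherwise $Q$ is \emph{regular}. Then select the maximal cubes $P\in T$ with $P\subseteq Q$ and
\begin{align*}
 o_P(g_Q)>\eps\qquad\text{or}\qquad\fint_{4P}|\nabla z_Q|^2>\eps^2,
\end{align*}
and let $T_Q$ consist of the cubes of $T$ that lie in $Q$ but in no such $P$. For small $\eps_0$, \eqref{E:z} shows that $Q\in T_Q$. The trees $T_Q$ partition $T$.

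\emph{Step 3: The size of $g_Q$.} Let $Q$ be regular and $b:=a_{v_Q}$. On $T_Q$ we have $\theta^bg_Q=\theta^af$. By Proposition~\ref{P:lintree},
\begin{align*}
 [g_Q]_{T_Q}\lesssim S^{b^\circ}_{T_Q}(g_Q)\leq S^b_{T_Q}(g_Q)+\|\theta^bg_Q-\theta^{b^\circ}g_Q\|_{\ell^2(T_Q)} .
\end{align*}
In case (I) the last term vanishes. In case (II) it is at most $\eps_0[g_Q]_{T_Q}$ by \eqref{E:H}, and can be absorbed. Summing the squares and using \eqref{E:tops}, we get
\begin{align}\label{E:sumg}
 \sum_{Q\text{ regular}}[g_Q]_{T_Q}^2\lesssim S^2 .
\end{align}

\emph{Step 4: Counting the selected cubes.} By \eqref{E:tops} the rough cubes have total measure $\lesssim\eps^{-2}S^2$, and so do their children. By Lemma~\ref{L:tree}(ii) and the weak type $(1,1)$ of $\mathcal M$, the cubes selected from a regular cube $Q$ have total measure at most
\begin{align*}
 C\eps^{-2}[g_Q]_{T_Q}^2+C\eps^{-2}\|\nabla z_Q\|^2 .
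\end{align*}
The second term vanishes for $Q=Q_0$. For the other $Q$ it is at most $\frac12|Q|$ if $\eps_0$ is small, by \eqref{E:z}. We sum, use \eqref{E:sumg}, and absorb:
\begin{align}\label{E:count}
 \sum_{Q\text{ rough}}|Q|+\sum_{Q\neq Q_0\text{ regular}}|Q|\lesssim\eps^{-2}S^2 .
\end{align}

\emph{Step 5: Comparison.} For a rough cube, Lemma~\ref{L:theta}(iii) with $s=1+\alpha$ in case (I) and $s=0$ in case (II) gives $\|\theta^a_Qf-\theta_Q^{a'}f\|\lesssim\kappa|Q|^{1/2}$.

Let $Q$ be regular. Drop the index $Q$ from $v,v',g,z$, and put $b:=a_v$ and $c:=a'_{v'}$. Since $f-v'=g+z$, Lemma~\ref{L:theta}(i) gives on $T_Q$
\begin{align}\label{E:four}
\begin{split}
 \theta^af-\theta^{a'}f={}&\big(\theta^bg-\theta^{b^\circ}g\big)+\big(\theta^{b^\circ}g-\theta^{c^\circ}g\big)-\theta^{c^\circ}z\\
 &+\big(\theta^{c^\circ}(g+z)-\theta^c(g+z)\big).
\end{split}
\end{align}
For $R\in T_Q$ we have $o_R(g)\leq\eps$ and $o_R(g+z)\leq C\eps\leq1$. So \eqref{E:H} bounds the first and the fourth term by a multiple of $K\kappa\eps^\alpha([g]_{T_Q}+\|\nabla z\|)$. The third term is $\lesssim\|\nabla z\|$ by \eqref{E:kato}. For the second term note that
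\begin{align*}
 |Da(\nabla v)-Da'(\nabla v')|\leq|Da(\nabla v)-Da'(\nabla v)|+\kappa|\nabla z|^\alpha .
\end{align*}
The first summand is at most $\kappa$ in case (II) and at most $\kappa|\nabla v|^\alpha$ in case (I). In case (I) we have $\fint_{4R}|\nabla v|^2\lesssim1$ for all $R\in T_Q$. For $R=Q$ this is \eqref{E:vp}, and otherwise it follows from Caccioppoli's inequality and $o_{\widehat R}(v)\leq o_{\widehat R}(f)+o_{\widehat R}(g)\leq2$. Also $\fint_{4R}|\nabla z|^2\leq1$ on $T_Q$. So Proposition~\ref{P:linpert} bounds the second term in \eqref{E:four} by a multiple of $\kappa[g]_{T_Q}$. Altogether,
\begin{align*}
 \|\theta^af-\theta^{a'}f\|_{\ell^2(T_Q)}\lesssim\kappa(1+K\eps^\alpha)[g_Q]_{T_Q}+(1+K\kappa\eps^\alpha)\|\nabla z_Q\| .
\end{align*}
Sum the squares over all selected cubes. By \eqref{E:z}, \eqref{E:sumg}, \eqref{E:count}, and $z_{Q_0}=0$,
\begin{align*}
 \|\theta^af-\theta^{a'}f\|_{\ell^2(T)}\lesssim\kappa(1+K\eps^\alpha)S+(1+K\kappa\eps^\alpha)\,\kappa\eps^{-1}S .
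\end{align*}
As $\kappa\leq\eps$, this is the claim.
\end{proof}

\begin{proposition}\label{P:compare}
There are $\kappa_1,C>0$, depending only on $d,m,\lambda,\Lambda$, such that the following holds. If $\kappa\leq\kappa_1$ and $a,a'\in\mathcal C(\kappa)$ satisfy $|a-a'|+|Da-Da'|\leq\kappa$, then for all trees $T$ and all $f$,
\begin{align*}
 e^{-C\kappa}S_T^a(f)\leq S_T^{a'}(f)\leq e^{C\kappa}S_T^a(f).
\end{align*}
\end{proposition}

\begin{proof}
In case (I) of Lemma~\ref{L:step} the field $a$ is linear, so $S_T^a(f)\lesssim[f]_T$ by Proposition~\ref{P:lintree}. Hence $K\leq C_2(\eps^{-1}+K\eps^\alpha)$, with $C_2$ independent of $n$ and $\eps$. Fix $\eps\leq\eps_0$ with $C_2\eps^\alpha\leq\frac12$. Since $K$ is finite, $K\leq2C_2/\eps$ for every $n$. For small $\kappa_1$, case (II) now applies to all trees and gives $S_T^{a'}(f)\leq(1+C\kappa)S_T^a(f)$. The hypotheses are symmetric in $a$ and $a'$.
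\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Write $\omega:=\omega_a$. Let $\rho\geq0$ be a smooth even function of integral one, supported in the unit ball of $\M$, with $L^1$-normalized dilates $\rho_r$. Convolving in $\xi$, define fields
\begin{align*}
 a_r(x,\xi):=(a*\rho_r)(x,\xi)-(a*\rho_r)(x,0)\qquad(r>0).
\end{align*}
Then $|a_r-a|\leq r\omega(r)$. If $\psi$ is bounded, even, of mean zero, and supported in the unit ball, then $a*\psi_r$ is an integral of second differences, so $|a*\psi_r|\lesssim r\omega(r)$. This gives the first three of the bounds
\begin{align}\label{E:moll}
 r|D^2a_r|+|\partial_ra_r|+r^2|\partial_rD^2a_r|+r|\partial_rDa_r|\lesssim\omega(r),
\end{align}
and the fourth follows from the second and third by Landau's inequality.

Put $\omega^*(r):=\int_r^\infty(r/t)^\alpha\omega(t)\,\frac{\mathrm dt}{t}$ and $\omega_j:=\omega^*(2^j)$. As $r\omega(r)$ is non-decreasing, $\omega(r)\lesssim\int_r^{2r}\omega\,\frac{\mathrm dt}{t}$. Therefore
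\begin{align*}
 \omega(r)\lesssim\omega^*(r)\lesssim\omega_j\lesssim1\quad(2^j\leq r\leq2^{j+1}),\qquad\sum_{j\in\mathbb Z}\omega_j\lesssim\Dini(a).
\end{align*}
We claim $a_r\in\mathcal C(Cr^{-\alpha}\omega^*(r))$. Let $s:=|\xi-\eta|$. For $s\leq r$ use the bound for $D^2a_r$. For $s>r$ compare with $Da_s$ by means of \eqref{E:moll}:
\begin{align*}
 |Da_r(\xi)-Da_r(\eta)|\lesssim\int_r^s\omega\,\frac{\mathrm dt}{t}+\omega(s)\lesssim(s/r)^\alpha\omega^*(r).
\end{align*}

Divide $[2^j,2^{j+1}]$ into $N$ equal intervals. Let $r,s$ be the endpoints of one of them and $h:=2^jN^{-1/2}$. By the claim and \eqref{E:moll}, the fields $a_r(h\,\cdot)/h$ and $a_s(h\,\cdot)/h$ satisfy the hypotheses of Proposition~\ref{P:compare} with $\kappa=C\omega_jN^{-\alpha/2}$. We fix $N=N(d,m,\lambda,\Lambda)$ so large that $\kappa\leq\kappa_1$ for all $j$. Applying the proposition $N$ times to $f/h$ and using Lemma~\ref{L:theta}(i), we see that $S_T^{a_r}(f)$ changes at most by a factor $e^{\pm C\omega_j}$ from $r=2^j$ to $r=2^{j+1}$.

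As $r\to0$, we have $a_r\to a$ uniformly. As $r\to\infty$, the derivatives $Da_r$ converge uniformly by \eqref{E:moll} and the Dini condition, while $D^2a_r\to0$. So there is a linear field $A$ with $\sup_{x,\xi}|a_r(x,\xi)-A(x)\xi|/|\xi|\to0$. Since $T$ is finite, Lemma~\ref{L:theta}(iii) lets us pass to both limits. With Proposition~\ref{P:lintree} for $A$ we arrive at
\begin{align}\label{E:final}
 e^{-C\Dini(a)}[f]_T\lesssim S_T^a(f)\lesssim e^{C\Dini(a)}[f]_T .
\end{align}

Let $T_n$ be the tree of all $R\subseteq Q$ with $\ell(R)\geq2^{-n}\ell(Q)$. Extending $f-f_{4Q}$ to $\R^d$ shows $[f]_{T_n}\lesssim\|\nabla f\|_{4Q}$. If $f_n$ is a mollification of $f$ at scale $2^{-n}\ell(Q)$, then Lemma~\ref{L:tree}(i) for the last generation shows $\|\nabla f_n\|_Q\lesssim[f]_{T_n}$. Let $n\to\infty$ in \eqref{E:final} and use Lemma~\ref{L:theta}(ii).
\end{proof}

\section{The Proof of Theorem~\ref{T:sharp}}\label{S:counter}

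\noindent By Propositions~\ref{P:sqrt} and~\ref{P:parabolic} we have to find $a$ and $f\in H^1(\Omega)$ with $\Q(f)=\infty$. It suffices to treat $d=1$. For $d>1$ let the one-dimensional field act on $\partial_1u$ and the identity on the other derivatives. Then the resolvents of a function of $x_1$ are the one-dimensional ones.

Write $\xi=(X,Y)\in\R^{25}\times\R$. We look for
\begin{align*}
 a(x,X,Y)=(X,\,Y+\phi(x,X)),\qquad f'=(Z,0),\qquad Z\in L^2((0,1);\R^{25}),
\end{align*}
where $\phi(x,\cdot)$ is $1$-Lipschitz and vanishes at $0$. Then $a$ is a field with $\lambda=\frac12$ and $\Lambda=2$. Let $\E_k$ denote averaging over dyadic intervals of length $2^{-k}$, and put
\begin{align*}
 I(\phi,Z):=\sum_{k\geq0}\big\|(\E_{k+1}-\E_k)\big[\phi(\cdot,\E_kZ)\big]\big\|^2 .
\end{align*}

\begin{lemma}\label{L:necessary}
If $\Q(f)<\infty$, then $I(\phi,Z)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{E:wk} the series $f-u_k=\sum_{j\geq k}w_j$ converges uniformly, and \eqref{E:trace} gives
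\begin{align*}
 \|\E_{k+1}(f-u_k)'\|\lesssim c_k:=\sum_{j\geq k}2^{(k-j)/2}\tilde e_j,\qquad\sum_kc_k^2<\infty .
\end{align*}
Write $u_k'=(X_k,Y_k)$. The flux $a(u_k')=(X_k,Y_k+\phi(X_k))$ has derivative $-\A u_k$, so $\|(1-\E_k)a(u_k')\|\leq e_k$. The first components yield $\|X_k-\E_kZ\|\lesssim c_k$. The last components yield $\|\E_{k+1}Y_k\|\lesssim c_k$ and then $\|(\E_{k+1}-\E_k)\phi(X_k)\|\lesssim c_k$. Since $\phi$ is Lipschitz, the claim follows.
\end{proof}

We shall make $\E_kZ$ imitate a Brownian path, which in high dimensions avoids itself in a quantitative way.

\begin{lemma}\label{L:BM}
Let $(W_s)_{s\in\R}$ be two-sided Brownian motion in $\R^{25}$. There is $c>0$ such that, with probability at least $\frac34$,
\begin{align*}
 |W_s-W_t|>c\min\{1,|s-t|\}^{2/3}\qquad(0\leq s\leq1,\ t\in\R,\ t\neq s).
\end{align*}
\end{lemma}

\begin{proof}
It suffices to obtain this almost surely with a random $c>0$. Let $h=2^{-i}$. There are $\lesssim h^{-4}$ pairs $s,t\in h^2\mathbb Z\cap[-2,3]$ with $|s-t|\geq h/2$. For each of them the event $|W_s-W_t|\leq3h^{2/3}$ has probability $\lesssim h^{25/6}$. By the Borel--Cantelli lemma none of these events occurs for large $i$. As $W$ is locally $\frac25$-H\"older, it follows that $|W_s-W_t|\geq h^{2/3}$ whenever $s\in[0,1]$, $h\leq|s-t|\leq2h$, and $i$ is large. For $|s-t|$ bounded from below, use compactness and the facts that $W$ is transient and has no double points \cite{MP}.
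\end{proof}

\begin{lemma}\label{L:block}
Let $J\geq1$ and $G_J:=\sum_{-J<j\leq J}\omega(2^j)$. There are $\phi$ and $Z$ as above with $\omega_a\leq\omega$, $\|Z\|^2\leq25\cdot4^J$, and $I(\phi,Z)\gtrsim4^JG_J^2$.
\end{lemma}

\begin{proof}
\emph{The path.} Regard $(0,1)$ as a probability space. Put $M:=16^J$ and $s_k:=k4^{-J}$ for $0\leq k\leq M$. Let $\zeta:(0,1)\to\R^{25}$ be a standard Gaussian vector, so that $\E_L\zeta$ is a function of $L$ binary digits. Split the first $M(L+1)$ binary digits of $x$ into consecutive blocks of length $L+1$, numbered $0,\dots,M-1$. The first digit of block $k$ defines a sign $\eta_k=\pm1$. Inserting the other $L$ digits into $\E_L\zeta$ defines a vector $\zeta_k$. All these variables are independent and have mean zero. Put
\begin{align*}
 Z_k:=2^{-J}\sum_{l<k}\zeta_l,\qquad Z:=Z_M .
\end{align*}
Then $\|Z\|^2\leq25\cdot4^J$ and $\E_{k(L+1)}Z=Z_k$. Moreover, $\eta_k$ is a unit vector in the range of $\E_{k(L+1)+1}-\E_{k(L+1)}$.

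For $-J<j\leq J$ let $\mathcal I_j$ be the division of $[0,4^J]$ into intervals of length $4^j$. Call $P\in\mathcal I_j$ \emph{good} at $x$ if
\begin{align*}
 |Z_k(x)-Z_l(x)|>c\,2^j\min\{1,4^{-j}|s_k-s_l|\}^{2/3}\qquad(s_k\in P,\ l\neq k).
\end{align*}
These are finitely many open conditions, and $(Z_k)_k$ converges in law to $(W_{s_k})_k$ as $L\to\infty$. By Lemma~\ref{L:BM} and Brownian scaling we can fix $L$ such that every $P$ is good with probability at least $\frac12$.

\emph{The values along the path.} Let $\psi_P$ be the tent function of height one on $P$, let $\epsilon_P$ be the sign of $\sum_{k<M}\psi_P(s_k)\eta_k$, and put
\begin{align*}
 y_k:=\sum_{-J<j\leq J}2^j\omega(2^j)\sum_{P\in\mathcal I_j\text{ good}}\epsilon_P\,\psi_P(s_k).
\end{align*}
Goodness is independent of the signs $\eta_k$. There are $4^{J-j}$ intervals in $\mathcal I_j$, and each has $\sum_k\psi_P(s_k)^2\gtrsim4^{J+j}$. So Khintchine's inequality gives
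\begin{align}\label{E:corr}
 \sum_{k<M}\int_0^1y_k\eta_k\dd x\gtrsim\sum_j2^j\omega(2^j)\,4^{J-j}\,2^{J+j}=8^JG_J .
\end{align}
Fix $x$, $k$, $l$, and let $r:=|Z_k-Z_l|$. In each $\mathcal I_j$ at most two intervals contribute to $y_k-y_l$. By goodness and the regularity of $\omega$,
\begin{align}\label{E:flat}
 |y_k-y_l|\lesssim\sum_j2^j\omega(2^j)\min\{1,(2^{-j}r)^{3/2}\}\lesssim r\omega(r).
\end{align}
In particular, $y_k=y_l$ if $Z_k=Z_l$. Also $y_0=0$ and $Z_0=0$.

\emph{The field.} For fixed $x$ let $E:=\{Z_0,\dots,Z_M\}$. Let $\phi(x,\cdot)$ be the Whitney extension of $Z_k\mapsto y_k$, which glues the values at nearest points of $E$ by a smooth partition of unity on the Whitney cubes of $\R^{25}\setminus E$, see \cite[Sec.~VI.2.2]{Stein}. It depends only on finitely many digits of $x$. With $\varrho:=\dist(X,E)>0$, estimate \eqref{E:flat} gives
\begin{align*}
 |D\phi(X)|+\varrho|D^2\phi(X)|\lesssim\omega(\varrho),\qquad|\phi(X)-y_k|\lesssim r\omega(r)\quad\text{if }|X-Z_k|\leq r .
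\end{align*}
So $\phi$ is Lipschitz. Consider a second difference at $X$ with step at most $r$. If $\varrho\geq2r$, it is $\lesssim r^2\omega(\varrho)/\varrho\lesssim r\omega(r)$. If $\varrho<2r$, all three values lie within $Cr\omega(r)$ of the same $y_k$. After multiplication by a small absolute constant, $\phi$ is therefore $1$-Lipschitz and $\omega_a\leq\omega$. Finally, by \eqref{E:corr} and the Cauchy--Schwarz inequality,
\begin{equation*}
 I(\phi,Z)\gtrsim\sum_{k<M}\Big(\int_0^1y_k\eta_k\dd x\Big)^2\gtrsim\frac{64^JG_J^2}{M}=4^JG_J^2.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
The hypotheses on $\omega$ imply $G_J\to\infty$. Choose an increasing sequence $(J_i)_{i\geq1}$ with $G_{J_i}^2\geq2^i$, and put $l_i:=2^{-i}4^{-J_i}$. The dyadic intervals $(l_i,2l_i)$ are disjoint. Transplant the pair of Lemma~\ref{L:block} for $J=J_i$ to $(l_i,2l_i)$ by an affine change of the variable $x$, and put $\phi=0$ and $Z=0$ elsewhere. Then $\omega_a\leq\omega$ and
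\begin{align*}
 \|Z\|^2\leq25\sum_il_i4^{J_i}<\infty,\qquad I(\phi,Z)\gtrsim\sum_il_i4^{J_i}G_{J_i}^2=\infty .
\end{align*}
Thus $f\in H^1$, while $\Q(f)=\infty$ by Lemma~\ref{L:necessary}.
\end{proof}

\end{document}
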